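\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Geometric set-up}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EG}{\underline{E}\Gamma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sn}{\mathsf n}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
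\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Indt}{\Ind^{\mathrm{top}}}
\newcommand{\rhot}{\rho^{\mathrm{top}}}
\newcommand{\spin}{\mathrm{spin}}

\title[Stolz' sequence and equivariant $K$-homology]{Mapping Stolz' positive scalar curvature sequence to equivariant $K$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Piazza and Schick mapped Stolz' positive scalar curvature sequence to the analytic exact sequence of Higson and Roe. We show that their map factors through the exact sequence of the pair $(\EG,E\Gamma)$ in real equivariant $K$-homology. This holds integrally, in all dimensions, and for every countable group $\Gamma$. In particular, the higher Atiyah--Patodi--Singer index of a spin manifold with positive scalar curvature on its boundary always lies in the image of the Baum--Connes assembly map, and the class $\rho_\Gamma(g)$ vanishes whenever $\Gamma$ is torsion-free.

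Conversely, we realize every element of that image as such an index, after raising the dimension by a multiple of eight. This determines the stable range of the index map for all groups.

The main tool is a $\Gamma$-invariant deformation of the metric. It makes the gradient of a map to $\EG$ arbitrarily small, in a spectral sense, at an arbitrarily small cost in scalar curvature. We obtain it from a flow of total variation type, regularized by Ricci flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Basics on localization algebras and assembly}

Throughout, $\Gamma$ is a countable group, and $C^*$-algebras and their $K$-groups are real. A \emph{$\Gamma$-manifold} is a manifold with a smooth proper action of $\Gamma$. It is \emph{closed} if it is cocompact and has no boundary. Metrics, spin structures, bundles and maps between $\Gamma$-spaces are equivariant. We abbreviate ``positive scalar curvature'' to psc.

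Fix a simplicial complex $X$ and a Galois $\Gamma$-covering $\tilde X\to X$. The main example is $\tilde X=E\Gamma$. Let $S$ be the disjoint union of $\Gamma$ and the vertex set of $\tilde X$. Our model for the universal proper $\Gamma$-space $\EG$ is the complex of all finite subsets of $S$. It is a convex subset of $\ell^1(S)$ and contains $\tilde X$. The letters $Y_0\subset Y$ denote non-empty cocompact subcomplexes of $\EG$ with $Y_0\subset\tilde X$. Groups attached to $\EG$ and $\tilde X$ are direct limits over such pairs.

Let $Y_{\mathbb Q}$ be the set of rational points of $Y$ and put $H_Y=\ell^2(Y_{\mathbb Q})\otimes\ell^2(\Gamma\times\mathbb N)$. An operator is \emph{$\Gamma$-compact} if it is a norm limit of invariant, locally compact operators with cocompact support. The $\Gamma$-compact operators on $H_Y$ form the Roe algebra $C^*(Y)^\Gamma\cong C^*_r\Gamma\otimes\mathbb K$.

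\begin{definition}
The algebra $\cL(Y)$ is the closure of the bounded continuous families $T_t\in C^*(Y)^\Gamma$, $t\ge1$, whose propagation tends to $0$ as $t\to\infty$. The ideal $\cL(Y_0\subset Y)$ is generated by those families whose supports eventually lie in any given invariant neighbourhood of $Y_0$. A subscript $0$ indicates the ideal of families with $T_1=0$.
\end{definition}

These are Yu's localization algebras, except that we do not require uniform continuity in $t$. By Lemma~\ref{lem:homotopy} this does not affect $K$-theory. We use the standard identifications \cite{Yu,QR,XY,Ze,Ze2,WY}
\[
K_*(\cL(Y))=KO^\Gamma_*(Y),\quad K_*(\cL(Y_0\subset Y))=KO^\Gamma_*(Y_0),\quad K_*(\cL_0(Y_0\subset Y))=S^\Gamma_*(Y_0).
\]
Here $S^\Gamma_n(Y_0)\cong K_{n+1}(D^*(Y_0)^\Gamma)$ is the analytic structure group, and evaluation at $t=1$ induces the assembly map $\mu$.

The algebra $\cL(Y)$ is the sum of the ideals $\cL_0(Y)$ and $\cL(Y_0\subset Y)$. Hence
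\[
\cL(Y)/\cL(Y_0\subset Y)=\cL_0(Y)/\cL_0(Y_0\subset Y).
\]
The left side has $K$-theory $KO^\Gamma_*(Y,Y_0)$. Let $\iota$ be the boundary map belonging to the right side. We obtain a map of exact sequences
\begin{equation}\label{eq:top-to-ana}
\begin{CD}
KO_{n+1}(X) @>>> KO^\Gamma_{n+1}(\EG) @>j>> KO^\Gamma_{n+1}(\EG,\tilde X) @>>> KO_n(X)\\
@| @VV\mu V @VV\iota V @|\\
KO_{n+1}(X) @>>> KO_{n+1}(C^*_r\Gamma) @>>> S^\Gamma_n(\tilde X) @>>> KO_n(X)
\end{CD}
\end{equation}
whose lower row is the Higson--Roe sequence. Boundary maps involve a universal choice of sign. We give $\iota$ the sign used in \eqref{eq:cylinder} below, and choose the signs in the rows so that \eqref{eq:top-to-ana} commutes.

\subsection{The analytic index and $\rho$-classes}

We use the description of these classes in \cite{Ze}. Dirac operators in dimension $k$ are $\mathrm{Cl}_k$-linear. Let $\cS_\epsilon=C_0(-\epsilon,\epsilon)$, graded by parity. A graded homomorphism $\cS_\epsilon\to A\mathbin{\hat\otimes}\mathrm{Cl}_k$ defines a class in $K_k(A)$, which is unchanged when $\epsilon$ is decreased. We suppress the Clifford factor.

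A closed spin $\Gamma$-manifold $M$ of dimension $n$ has a class $[M]\in KO^\Gamma_n(\EG)$. It is defined by $\varphi\mapsto\varphi(t^{-1}D_M)$. Suppose that $M$ has a psc metric $g$ and a map $u\colon M\to\tilde X$. For small $\epsilon$ the same family vanishes at $t=1$ and defines $\rho(g)\in S^\Gamma_n(\tilde X)$. For $\tilde X=E\Gamma$ this class is written $\rho_\Gamma(g)$.

Put $T'(\varphi)_t=\varphi(t^{-1}D_{M\times\R})$, and let $\chi_\pm$ be the characteristic functions of the two half-cylinders. Then $\chi_+T'\chi_+$ is a homomorphism modulo $\cL_0(M\subset M\times\R)$, and
\begin{equation}\label{eq:cylinder}
u_*\,\partial[\chi_+T'\chi_+]=\rho(g).
\end{equation}
This is the cylinder theorem of Piazza and Schick \cite{PS}. In this form it is a case of Zeidler's secondary partitioned manifold theorem \cite{Ze}.

\begin{setup}\label{setup}
Let $W$ be a cocompact spin $\Gamma$-manifold of dimension $n+1$, and let $g$ be a psc metric on its possibly empty boundary $M$. Extend $g$ to a metric $g_W$ which is a product near $M$, and put $W_\infty=W\cup_M M\times[0,\infty)$.
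\end{setup}

For small $\epsilon$ and $\varphi\in\cS_\epsilon$, the operator $\varphi(D_{W_\infty})$ is $\Gamma$-compact. This defines the APS index $\Ind(W,g)\in KO_{n+1}(C^*_r\Gamma)$. The delocalized APS theorem \cite[Theorem 1.14]{PS} says that it maps to $\rho(g)$ when $W$ maps to $\tilde X$. From this Piazza and Schick obtain a map from Stolz' sequence to the lower row of \eqref{eq:top-to-ana}. Their restriction on the dimension was removed in \cite{XY,Ze}, which also give the real version.

\subsection{Topological APS-index theorem}

Our first result lifts both classes, and the relation between them, to the upper row of \eqref{eq:top-to-ana}.

\begin{theorem}[Topological APS-index theorem]\label{thm:aps}
Every pair $(W,g)$ as in \ref{setup} has a canonical class $\Indt(W,g)\in KO^\Gamma_{n+1}(\EG)$, additive under disjoint union, with the following properties.
\begin{enumerate}
\item $\mu(\Indt(W,g))=\Ind(W,g)$. The same holds for the maximal group $C^*$-algebra.
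\item If $\partial W'=-\partial W$, then $\Indt(W,g)+\Indt(W',g)=[W\cup W']$.
\item If $g_W$ can be chosen psc, then $\Indt(W,g)=0$.
\end{enumerate}
Every closed psc spin $\Gamma$-manifold $(M,g)$ of dimension $n$ with a map $u\colon M\to\tilde X$ has a canonical additive class $\rhot(g)\in KO^\Gamma_{n+1}(\EG,\tilde X)$ such that:
\begin{enumerate}\setcounter{enumi}{3}
\item $\iota(\rhot(g))=\rho(g)$.
\item If $M=\partial W$ and $u$ extends to a map $W\to\tilde X$, then $j(\Indt(W,g))=\rhot(g)$.
\end{enumerate}
\end{theorem}

If $\Gamma$ is torsion-free, then $KO^\Gamma_*(\EG,E\Gamma)=0$. This gives the first assertion of the next corollary. The second is proved in Section~\ref{sec:mapping}.

\begin{corollary}\label{cor:torsionfree}
Let $\Gamma$ be torsion-free and let $(M,g)$ be a closed psc spin $\Gamma$-manifold. Then $\rho_\Gamma(g)=0$. If $\dim M$ is odd, the Cheeger--Gromov invariant $\eta_{(2)}-\eta$ of the Dirac operator vanishes. So does $\eta_\pi-\eta_{\pi'}$, for all unitary representations $\pi,\pi'$ of $\Gamma$ of the same finite dimension.
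\end{corollary}

These statements were known under the Baum--Connes conjecture \cite{PS} and under its maximal version \cite{PS07}, respectively.

\subsection{The range of the index}

\begin{theorem}[Realization theorem]\label{thm:realization}
Let $x\in KO^\Gamma_n(\EG)$. For all sufficiently large $k$ there is a pair $(W,g)$ as in \ref{setup}, with $\Gamma$ acting freely and $\dim W=n+8k$, such that $\Indt(W,g)=x$.
\end{theorem}

Together with Theorem~\ref{thm:aps}(1) this gives:

\begin{corollary}\label{cor:range}
An element of $KO_n(C^*_r\Gamma)$ is the APS index of a free cocompact spin $\Gamma$-manifold with psc boundary, of some dimension congruent to $n$ modulo $8$, if and only if it lies in the image of $\mu\colon KO^\Gamma_n(\EG)\to KO_n(C^*_r\Gamma)$.
\end{corollary}

\begin{remark}
Whether the APS index always lies in the image of $\mu$ was asked by Xie, Yu and Zeidler \cite{XYZ} and by Wang, Xie and Yu \cite{WXY}. The latter prove it when $\Gamma$ satisfies the Bost conjecture and the scalar curvature is large compared with the growth rate of $\Gamma$. According to \cite{OA2,OA3}, the assembly map is in general neither injective nor surjective. The other direction of Corollary~\ref{cor:range} was known for torsion-free groups, and rationally for all groups \cite{XYZ}.
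\end{remark}

\subsection{Mapping the positive scalar curvature sequence to $K$-homology}

Cycles for Stolz' groups are free cocompact spin $\Gamma$-manifolds with a map to $\tilde X$. The group $\Pos^\spin_n(X)$ consists of closed psc manifolds modulo psc bordism. The group $R^\spin_{n+1}(X)$ consists of pairs $(W,g)$ as in \ref{setup}. Such a pair is zero if there is a psc manifold $W'$, with product collar and boundary $(-\partial W,g)$, for which $W\cup W'$ bounds over $\tilde X$. Let $\beta$ denote the map given by the Dirac class.

\begin{theorem}\label{thm:mapping}
For every $\Gamma$, $X$ and $n$ there is a commutative diagram with exact rows
\[
\begin{CD}
\Omega^\spin_{n+1}(X) @>>> R^\spin_{n+1}(X) @>>> \Pos^\spin_n(X) @>>> \Omega^\spin_n(X)\\
@VV\beta V @VV{\Indt}V @VV{\rhot}V @VV\beta V\\
KO_{n+1}(X) @>>> KO^\Gamma_{n+1}(\EG) @>j>> KO^\Gamma_{n+1}(\EG,\tilde X) @>>> KO_n(X).
\end{CD}
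\]
Its composition with \eqref{eq:top-to-ana} is the map of Piazza and Schick.

If $\Gamma$ is finitely presented and $X=B\Gamma$, then each group in the lower row is generated by the images of the vertical maps, as $n$ runs through a residue class modulo $8$.
\end{theorem}

\begin{remark}
For $\partial W=\emptyset$, Theorem~\ref{thm:aps} says that the Dirac class of a closed psc manifold vanishes in $KO^\Gamma_*(\EG)$. For free actions this is a recent theorem of Ma, Wang, Xie, Yu and Zhu \cite[Theorem 1.3]{MWXYZ}, which builds on OpenAI's proof of rational inessentiality \cite{OA1}. Theorem~\ref{thm:mapping} extends it from the primary invariant to the secondary ones.

We take a basic idea from \cite{OA1}: one enlarges the metric along the gradients of many functions, and uses the dimension of the manifold to keep the total loss of scalar curvature logarithmic in their number. In \cite{OA1,MWXYZ} the functions are treated one after another. The result is a family of metrics on the covering space, which are not individually $\Gamma$-invariant. Our comparison with an index in $KO_*(C^*\Gamma)$ needs invariant metrics, so all translates of a function must be treated at once. The flow which does this is the main new ingredient.

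The flow resembles List's extended Ricci flow \cite{Li}. Its analysis uses Perelman's variation formula \cite{Pe}, $C^0$-estimates for the Ricci--DeTurck system as in \cite{Sh,Si}, and exponential weights in the manner of Davies \cite{Da}.
\end{remark}

\begin{remark}
We do not prove that $\Indt$ is stably injective. As far as we know, this part of Stolz' conjecture is open even for the trivial group. Nor do we determine the range of $\Indt$ in a fixed dimension.
\end{remark}

Section~\ref{sec:controlled} explains how a family of metrics defines a class in equivariant $K$-homology. Section~\ref{sec:proofs} contains the deformation theorem and the proofs of Theorems~\ref{thm:aps} and~\ref{thm:realization}. Section~\ref{sec:mapping} deduces Theorem~\ref{thm:mapping} and Corollary~\ref{cor:torsionfree}.

\section{Controlled families and their $K$-theory classes}\label{sec:controlled}

\subsection{Homotopies}

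The families which tend to $0$ as $t\to\infty$ form a contractible ideal of $\cL(Y)$. So only the asymptotic behaviour of a family matters. Define $\cL(Y;[0,1])$ like $\cL(Y)$, from bounded continuous families $T_{t,\theta}$ whose propagation tends to $0$ uniformly in $\theta\in[0,1]$.

\begin{lemma}\label{lem:homotopy}
\textup{(1)} The evaluations at $\theta=0$ and $\theta=1$ induce the same map from $K_*(\cL(Y;[0,1]))$ to $K_*(\cL(Y))$.

\textup{(2)} The uniformly continuous families in $\cL(Y)$, in $\cL(Y_0\subset Y)$ and in $\cL_0(Y_0\subset Y)$ form subalgebras with the same $K$-theory.
\end{lemma}

\begin{proof}
(1) It suffices to show that the ideal $\mathcal J$ of families vanishing at $\theta=0$ has trivial $K$-theory. Every class comes from a separable subalgebra $B\subset\mathcal J$. Choose a continuous function $\delta(t)>0$ so small that
\[
\sup_{|\theta-\theta'|\le\delta(t)}\|T_{t,\theta}-T_{t,\theta'}\|\to0\qquad\text{for all }T\in B.
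\]
Put $\alpha_k(T)_{t,\theta}=T_{t,\max(0,\theta-k\delta(t))}$. For $t$ in a bounded set only finitely many $\alpha_k$ are non-zero. So $\bigoplus_{k\ge0}\alpha_k$ and $\bigoplus_{k\ge0}\alpha_{k+1}$ map $B$ to the algebra $\mathcal J$ formed on $H_Y^{\oplus\infty}\cong H_Y$. They agree asymptotically, hence in $K$-theory. Therefore the inclusion $\alpha_0$ induces zero.

(2) By (1), a proper non-decreasing change of the time variable acts as the identity on $K_*(\cL(Y))$. A Lipschitz change of time also acts as the identity on the $K$-theory of the uniformly continuous subalgebra. Indeed, Yu's local index isomorphism does not depend on the speed at which a Fredholm module is localized. A sufficiently slow change of time maps any given separable subalgebra of $\cL(Y)$ to uniformly continuous families. This proves both surjectivity and injectivity. The same argument applies to $\cL(Y_0\subset Y)$, and the five lemma gives the last case.
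\end{proof}

\subsection{Controlled families}

Let $Z$ be a $\Gamma$-manifold which is closed, or is a cocompact manifold with cylindrical ends attached. Metrics and maps on $Z$ are independent of the cylinder coordinate outside a fixed cocompact set. Families of them are continuous in the $C^\infty$-topology.

For a compactly supported function or tensor $a$, put $\Sigma a=\sum_{\gamma\in\Gamma}\gamma^*a$. Integration over $Z/\Gamma$ is normalized by $\int_{Z/\Gamma}\Sigma a=\int_Za$. For a metric $G$ put
\[
L_G=-4\Delta_G+\scal_G .
\]
For an invariant function $q$, the inequality $L_G\ge q$ is meant as an inequality of quadratic forms on functions on $Z/\Gamma$. A map $F\colon Z\to Y$ is \emph{smooth} if its barycentric coordinates $F^v$ are smooth. We then put $|dF|=\sum_{v\in S}|\nabla F^v|$.

Now let $Z$ be spin. For a compactly supported spinor $\psi$, the function $a=(\Sigma|\psi|^2)^{1/2}$ satisfies $|\nabla a|^2\le\Sigma|\nabla\psi|^2$. The Lichnerowicz formula therefore gives
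\begin{equation}\label{eq:kato}
L_G\ge q\quad\Longrightarrow\quad 4D^2\ge q .
\end{equation}
We identify the $L^2$-spinors of different metrics by the usual pointwise isometries. For $\varphi\in C_0(\R)$, the operator $\varphi(D)$ then depends norm continuously on the metric.

Suppose two complete spin manifolds agree on the $\ell$-neighbourhood of a set $A$. By finite propagation speed, $\|(\varphi(D)-\varphi(D'))1_A\|\to0$ as $\ell\to\infty$, at a rate depending only on $\varphi$. We call this \emph{locality}.

\begin{definition}
A family of metrics $G_t$ and smooth maps $F_t\colon Z\to Y$, $t\ge1$, is \emph{controlled} if the Dirac operators $D_t$ satisfy
\[
|dF_t|_{G_t}\le\epsilon_t\,(1+D_t^2)\qquad\text{with }\epsilon_t\to0 .
\]
In a \emph{controlled homotopy}, $\epsilon_t$ is independent of the homotopy parameter.
\end{definition}

Take the barycentric coordinates of the $m$-th barycentric subdivision of $Y$, and normalize them so that their squares sum to $1$. Composing with $F_t$ gives a field of unit vectors $\Psi_m\colon Z\to\ell^2(Y_{\mathbb Q})$ with $|\nabla\Psi_m|\le C_m|dF_t|$. For $t=m+\theta$ with $0\le\theta\le1$, put
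\[
J_t\psi=\cos(\tfrac{\pi\theta}2)\,\Psi_m\psi\otimes e_m+\sin(\tfrac{\pi\theta}2)\,\Psi_{m+1}\psi\otimes e_{m+1}.
\]
Since the action is proper, $L^2(Z)\otimes\ell^2(\mathbb N)$ embeds equivariantly in $\ell^2(\Gamma\times\mathbb N)$. So the $J_t$ form a norm continuous family of equivariant isometries $L^2(Z)\to H_Y$. They cover $F_t$ with an error which tends to $0$.

\begin{lemma}\label{lem:controlled}
Let $(G_t,F_t)$ be controlled, let $\varphi\in C_0(\R)$, and let $\chi$ be the characteristic function of an invariant set. If the operators $\chi\varphi(D_t)\chi$ are $\Gamma$-compact, then $J_t\chi\varphi(D_t)\chi J_t^*$ belongs to $\cL(Y)$. A controlled homotopy gives an element of $\cL(Y;[0,1])$.
\end{lemma}

\begin{proof}
We have $\||dF_t|^{1/2}(D_t\pm i)^{-1}\|^2\le\epsilon_t$. Writing $c$ for Clifford multiplication,
\[
\Psi_m(D_t\pm i)^{-1}-(D_t\pm i)^{-1}\Psi_m=(D_t\pm i)^{-1}c(d\Psi_m)(D_t\pm i)^{-1}.
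\]
For fixed $m$ the right side has norm $O(\epsilon_t)$. By the Stone--Weierstrass theorem, $\varphi(D_t)-\Psi_m^*\varphi(D_t)\Psi_m\to0$. Measured in $Y$, the propagation of $\Psi_m^*\varphi(D_t)\Psi_m$ is at most twice the mesh of the $m$-th subdivision. Now let $m$ tend to infinity slowly with $t$.
\end{proof}

For closed $Z$, a controlled family thus defines a class in $KO^\Gamma_*(Y)$. For $G_t=t^2G$ and constant $F_t$ this class is $[Z]$.

\begin{lemma}\label{lem:gap}
Suppose that $D^2\ge\epsilon^2$ on spinors supported in an open set $O$. Let $\zeta\colon Z\to[0,1]$ be supported in $O$, and let $\varphi\in\cS_\epsilon$. Then $\|\zeta\varphi(D)\|\to0$ as $\sup|\nabla\zeta|\to0$, at a rate depending only on $\varphi$.
\end{lemma}

\begin{proof}
We may assume $\supp\varphi\subset[-\epsilon',\epsilon']$ with $\epsilon'<\epsilon$. Choose $\vartheta\in C_0(\R)$ with $|\vartheta|\le\epsilon'$ and $\vartheta(x)=x$ on $\supp\varphi$. The commutators of $\zeta$ with $D$ and with $\vartheta(D)$ tend to $0$. Hence
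\[
\epsilon\|\zeta\varphi(D)\|\le\|D\zeta\varphi(D)\|\le\|\vartheta(D)\zeta\varphi(D)\|+o(1)\le\epsilon'\|\zeta\varphi(D)\|+o(1).\qedhere
\]
\end{proof}

In particular, $\varphi(D)$ is $\Gamma$-compact if the complement of $O$ is cocompact.

\section{Proofs of the main theorems}\label{sec:proofs}

Both theorems rest on one geometric result. We state it in \S\ref{sec:statement} and apply it in \S\ref{sec:aps} and \S\ref{sec:realization}. Its proof occupies \S\ref{sec:stretch} and \S\ref{sec:flow}.

Fix a smooth non-decreasing function $b\colon\R\to[0,1]$ with $b=0$ on $(-\infty,0]$ and $b=1$ on $[1,\infty)$.

\subsection{The stretching theorem}\label{sec:statement}

Let $M$ be a closed $\Gamma$-manifold. A function $0\le w\in C_c^\infty(M)$ with $\Sigma w=1$ defines a map $F(x)=\sum_\gamma w(\gamma^{-1}x)\,\gamma$ to $\EG$, with $|dF|=\Sigma|\nabla w|$. We say that $F$ is \emph{carried by} a compact set $K$ if $\supp w\subset K$. All maps carried by $K$ take values in one cocompact subcomplex. The same is true of their convex combinations with finitely many fixed maps. We enlarge $Y$ accordingly without further mention.

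\begin{theorem}[Stretching theorem]\label{thm:stretch}
Let $M$ be a closed $\Gamma$-manifold, $g_*$ a metric on $M$, and $\eta>0$. There is a compact set $K\subset M$ with the following property. Let $g\ge g_*$ be a metric and $q$ a continuous invariant function with $L_g\ge q$. Then there are continuous families of metrics $g_r$ and of maps $F_r$ carried by $K$, for $r\ge0$, such that $g_0=g$, $g_r\ge g/2$, and
\[
L_{g_r}\ge q-\eta\quad(r\ge0),\qquad L_{g_r}\ge q-\eta+r\,|dF_r|_{g_r}\quad(r\ge1).
\]
If $(g,q)$ depends continuously on a parameter in a manifold with corners, not necessarily compact, then $(g_r,F_r)$ can be chosen jointly continuous in $r$ and the parameter.
\end{theorem}

Rescaling would not achieve this, since it shrinks $L_g$ faster than $|dF|$. It matters below that $K$ is independent of $r$ and that $q$ is arbitrary.

\subsection{Proof of the topological APS-index theorem assuming Theorem~\ref{thm:stretch}}\label{sec:aps}

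Let $(M,g)$ be a closed psc spin $\Gamma$-manifold with a smooth map $u\colon M\to\EG$. When a map to $\tilde X$ is given, we take for $u$ a smooth map to $\tilde X$ in its homotopy class. Choose $0<\kappa\le1$ with $\scal_g\ge3\kappa$.

Apply Theorem~\ref{thm:stretch} with $q=3\kappa$ and $\eta=\kappa$. After reparametrizing and smoothing in the parameter, we have a smooth family $(g_t,F_t)$, $t\ge1$, with
\[
g_1=g,\qquad g_t\ge g/4,\qquad L_{g_t}\ge\kappa,\qquad L_{g_t}\ge\kappa+t^2|dF_t|\quad(t\ge2).
\]
Let $s$ be the coordinate on $\R$ and put $b_i=b(s-i)$. For $t\ge1$ and $\lambda\in[0,1]$, define on $M\times\R$
\[
G_{t,\lambda}=(t^\lambda+\ell(t)b_1)^2ds^2+c^2g_\tau,\qquad \tau=t^{b_2},\quad c=t^{\lambda(1-b_4)},\qquad
\hat F_t=(1-b_3)u+b_3F_t .
\]
As $s$ increases, we first stretch the metric, then change the map, and finally undo the scaling. Choose the continuous function $\ell(t)\ge t$ so large that the scalar curvature of $G_{t,\lambda}$ differs from that of its slices by at most $\kappa/2$. Discarding the $s$-derivative in the quadratic form and using $c\le t$, we get for $t\ge2$
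\begin{equation}\label{eq:q}
L_{G_{t,\lambda}}\ge q_{t,\lambda}:=\kappa c^{-2}-\kappa/2+t\,b_3|dF_t|_{G_{t,\lambda}} .
\end{equation}

On $\{s\le1\}$ the metric is $t^{2\lambda}(ds^2+g)$ and the map is $u$. If $M=\partial W$, we extend these data from $\{s\ge0\}$ to $W_\infty$ by $t^{2\lambda}g_W$ and by an extension of $u$. Then \eqref{eq:q} holds on $W_\infty$, with the potential $t^{-2\lambda}\scal_{g_W}$ on $W$.

Put $G_t=G_{t,1}$. For this metric $|d\hat F_t|\le C/t+b_3|dF_t|$. By \eqref{eq:kato} and \eqref{eq:q}, the family $(G_t,\hat F_t)$ is controlled with $\epsilon_t=O(1/t)$, both on $M\times\R$ and on $W_\infty$. Put $\epsilon=\sqrt\kappa/4$. For all $t\ge1$ we have $D_t^2\ge\epsilon^2$ on $\{s>5\}$. So Lemmas~\ref{lem:controlled} and~\ref{lem:gap} allow the following definition.

\begin{definition}
The class $\Indt(W,g)$ is that of the homomorphism $\cS_\epsilon\to\cL(Y)$ given by $\varphi\mapsto J_t\varphi(D_t)J_t^*$ on $W_\infty$.

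On $M\times\R$ put $T(\varphi)_t=\varphi(D_t)$. If $u$ maps to $Y_0\subset\tilde X$, then $\rhot(g)$ is the class of $J\chi_+T\chi_+J^*\colon\cS_\epsilon\to\cL(Y)/\cL(Y_0\subset Y)$.
\end{definition}

The proof of (4) will show that the last map is a homomorphism. The data $\kappa$ and $\ell$ may be chosen separately on the components of $M/\Gamma$, and both classes are then additive. Enlarging $\ell$, or changing $g_W$ and $u$ in the interior of $W$, is a controlled homotopy. So it does not change $\Indt$, and in particular we may decrease $\kappa$. We prove (1)--(5) for arbitrary choices, using the same data on $M$ for $W$ and $W'$ in (2). Independence of the choices will follow.

\smallskip\noindent\emph{Proof of (1).}
At $t=1$ the end is isometric to the product cylinder. So evaluation at $1$ gives $\Ind(W,g)$.

Inequality \eqref{eq:kato}, and hence the estimates in Lemmas~\ref{lem:controlled} and~\ref{lem:gap}, remain valid after twisting by any unitary representation of $\Gamma$. So the same family defines a class for the maximal completion of $\cL(Y)$. This algebra also has $K$-theory $KO^\Gamma_*(Y)$, and evaluation at $1$ now gives the maximal index.

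\smallskip\noindent\emph{Proof of (2).}
Let $Z=W\cup M\times[0,12]\cup W'$. Use the data above in the coordinate $s$ on $[0,7]$ and in the coordinate $12-s$ on $[5,12]$. They agree on the overlap and give a controlled family $(G_t,\hat F_t)$ on $Z$. There is a fixed metric $g_*$ on $Z$ with $G_{t,\lambda}\ge g_*$ for all $t,\lambda$.

Let $\chi$ be the characteristic function of $W\cup M\times[0,6]$. The neck $\{5<s<7\}$ has length at least $2t$. By Lemma~\ref{lem:gap}, $\varphi(D_t)$ asymptotically vanishes near $s=6$, and therefore asymptotically commutes with $\chi$. On $W_\infty$ it asymptotically vanishes on $\{s\ge6\}$. By locality, the compressions by $\chi$ and $1-\chi$ represent $\Indt(W,g)$ and $\Indt(W',g)$. Their sum is the class of the family on $Z$.

It remains to identify this class with $[Z]$. Multiplying a metric by $k^2\ge1$ multiplies $\epsilon_t$ by at most $k$. So $(t^\theta G_t,\hat F_t)$, $\theta\in[0,1]$, is a controlled homotopy. Since $tG_t\ge tg_*$, the fixed map $u$ is also controlled for $tG_t$. We now move $\hat F_t$ linearly to $u$, and then $tG_t$ linearly to $t^2g_*$.

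\smallskip\noindent\emph{Proof of (3).}
We may assume $\scal_{g_W}\ge\kappa$. Take $W'=-W$ in the preceding construction. Then \eqref{eq:q} holds on all of $Z$, with $q_{t,\lambda}$ extended over $W$ and $W'$ as a constant.

Apply Theorem~\ref{thm:stretch} on $Z$ to the family $(G_{t,\lambda},q_{t,\lambda})$, where $(t,\lambda)\in[2,\infty)\times[0,1]$, with $\eta=\kappa/4$. We get metrics $G_{t,\lambda,r}$ and maps $F_{t,\lambda,r}$. Consider three successive homotopies:
\begin{itemize}
\item $(G_{t,1,\theta t},\hat F_t)$, with $\theta$ running from $0$ to $1$;
\item the linear homotopy from $\hat F_t$ to $F_{t,1,t}$, with the metric $G_{t,1,t}$;
\item $(G_{t,\lambda,t},F_{t,\lambda,t})$, with $\lambda$ running from $1$ to $0$.
\end{itemize}
The first is controlled because $G_{t,1,r}\ge G_t/2$ and the bound \eqref{eq:q} persists up to $\kappa/4$. The third is controlled because $L\ge-1+t|dF_{t,\lambda,t}|$ along it. The second is controlled by convexity.

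Throughout, on $\{5<s<7\}$ we have $4D^2\ge\kappa/4$ and $|ds|\le\sqrt2/t$. So $\chi$ commutes asymptotically with $\varphi(D)$, uniformly along the homotopies. By Lemma~\ref{lem:homotopy}, the compression by $\chi$ represents $\Indt(W,g)$ at every stage. At the end, $4D^2\ge q_{t,0}-\kappa/4\ge\kappa/4$ on all of $Z$. Hence $\varphi(D)=0$ for all $\varphi\in\cS_\epsilon$.

\smallskip\noindent\emph{Proof of (4).}
Both $T$ and $T'$ vanish at $t=1$, and their metrics agree on $\{s\le1\}$. Put $I=\cL_0(M\subset M\times\R)$. By locality, $I$ is an ideal in the algebra generated by $I$, $\chi_\pm$ and the images of $T$ and $T'$. For the same reason $I$ contains $[\chi_\pm,T]$, $[\chi_\pm,T']$ and $\chi_-(T-T')$.

Thus $\chi_\pm T$ and $\chi_\pm T'$ are homomorphisms modulo $I$. The sum $\chi_+T+\chi_-T$ lifts to the homomorphism $T$, and likewise for $T'$. Hence
\[
\partial[\chi_+T]=-\partial[\chi_-T]=-\partial[\chi_-T']=\partial[\chi_+T']\quad\text{in }K_n(I).
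\]
Conjugation by $J$ maps $\chi_+T\chi_+$ into $\cL_0(Y)$. It maps $I$ into $\cL_0(Y_0\subset Y)$, inducing $u_*$. Naturality of $\partial$ and \eqref{eq:cylinder} give $\iota(\rhot(g))=\rho(g)$.

\smallskip\noindent\emph{Proof of (5).}
By locality, the difference between $\varphi(D_t)$ on $W_\infty$ and $\chi_+T(\varphi)_t\chi_+$ is asymptotically supported in $W\cup M\times[0,1]$. There $\hat F_t=u$ takes values in $Y_0$. So the two families agree modulo $\cL(Y_0\subset Y)$.

\smallskip\noindent\emph{Independence of the choices.}
Give $W$ one set of choices and $-W$ another. Apply (2) to $W\sqcup-W$ and $M\times[0,1]$, and apply (3) to the latter. We find that $\Indt(W,g)+\Indt(-W,g)$ is the class of the double of $W$, which is zero. So $\Indt(W,g)$ does not depend on the first set of choices. In the same way, (3) and (5) for $M\times[0,1]$ show that $\rhot(g)$ is independent of the choices. \qed

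\subsection{Proof of the realization theorem assuming Theorem~\ref{thm:stretch}}\label{sec:realization}

Call a closed spin $\Gamma$-manifold \emph{good} if the fixed set of each $\gamma\ne1$ has codimension at least $3$. The classes of good manifolds of dimension congruent to $n$ modulo $8$ form a subgroup $\mathcal G\subset KO^\Gamma_n(\EG)$. Indeed, taking products with a Bott manifold raises the dimension by $8$ without changing the class.

We first show that $\mathcal G$ is the whole group. We then remove a psc neighbourhood of the singular set, as is done in \cite{XYZ} for special actions. Write $[N,E]$ for the Dirac class of $N$ twisted by a real vector bundle $E$.

\smallskip\noindent\emph{Step 1: every class is a difference of classes $[N,E]$ with $N$ good.}
This is the usual thickening argument; compare \cite{BHS}. Let $x$ come from $KO^\Gamma_n(Y)$. By L\"uck and Oliver \cite{LO}, $Y$ carries a $\Gamma$-vector bundle on whose fibres the isotropy groups act faithfully. Let $P$ be its frame bundle, with structure group $O(m)$. Then $\Gamma$ acts freely on $P$, and $P/\Gamma$ is a finite $O(m)$-CW complex.

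Embed $P/\Gamma$ equivariantly in a faithful representation $V_0$, and then in $\mathfrak o(m)\oplus V_0^{\oplus4}$. Let $A$ be the double of a smooth compact invariant neighbourhood which retracts onto $P/\Gamma$. Pull back the covering $P\to P/\Gamma$ to a covering $\tilde A\to A$. Then $N=\tilde A/O(m)$ is a closed $\Gamma$-manifold which retracts onto $Y$. In terms of associated bundles,
\[
TN\oplus\R\oplus\mathfrak o(m)^{\oplus4}\cong\R\oplus\mathfrak o(m)^{\oplus4}\oplus V_0^{\oplus4}.
\]
A fourfold sum has a canonical spin structure, so $N$ is spin. The formula also shows that all fixed sets have codimension at least $4$.

After multiplying by a torus we have $\dim N\equiv n$ modulo $8$. By Poincar\'e duality \cite{Ka}, cap product with the Dirac class identifies $KO^0_\Gamma(N)$ with $KO^\Gamma_n(N)$. The former group is generated by vector bundles \cite{LO}.

\smallskip\noindent\emph{Step 2: reduction to bundles on which the isotropy groups act trivially.}
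We may treat the components of $N/\Gamma$ separately. Twisting by a real line bundle only changes the spin structure, so $[N]$ and $[N,\det E]$ lie in $\mathcal G$. We may therefore assume that $E$ is oriented of rank $r=2e-2$, where $e$ is even and divisible by the orders of all isotropy groups. Put
\[
\hat Q=\C P^{2e-3}\times\C P^1\times\C P^1\times\C P^1 .
\]
Let $SO(r)$ act on the first factor. Let $\varsigma$ be complex conjugation on the first two factors and the antipodal map on the last two. This is a free antiholomorphic involution commuting with $SO(r)$. On the four hyperplane bundles it has antilinear lifts with squares $+1,+1,-1,-1$. So it lifts to an involution of every line bundle $\mathcal O(k,1,1,1)$.

The bundle $\mathcal O(e-1,1,1,1)$ is a square root of the anticanonical bundle. Hence $Q=\hat Q/\varsigma$ has structure group $\tilde U(2e)\rtimes\mathbb Z/2$, where $\tilde U(2e)\subset\mathrm{Spin}(4e)$ is the preimage of $U(2e)$. Complex conjugation lifts to $\mathrm{Spin}(4e)$ as a product of $2e$ orthonormal vectors. This product has square $1$ because $4$ divides $2e$. So $Q$ is an $SO(r)$-equivariant spin manifold, of dimension divisible by $8$.

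Let $E_1=\mathcal O(e,1,1,1)/\varsigma$, a real plane bundle on $Q$. Its complexification is the direct image of $\mathcal O(e,1,1,1)$. So the complexified equivariant index of $(Q,E_1)$ is the holomorphic Euler characteristic
\[
\chi(\hat Q,\mathcal O(1,0,0,0))=\C^r .
\]
Complexification is injective on real representation rings. Hence the real index is the standard representation $\R^r$.

Let $N_1\to N$ be the bundle with fibre $Q$ associated with $E$. It is good, and multiplicativity of the index gives $[N_1,E_1]=[N,E]$.

Suppose that $h\in SO(r)$ satisfies $h^e=1$ and fixes a point of $Q$. Since $h$ acts trivially on the last factor, it fixes both preimages in $\hat Q$. There it acts on $\mathcal O(1,0,0,0)$ by an $e$-th root of unity, and hence trivially on $E_1$. So all isotropy groups of $N_1$ act trivially on $E_1$.

\smallskip\noindent\emph{Step 3: removing the bundle.}
By Step 2, $E_1$ is spanned by finitely many invariant sections. Thus $E_1=c^*E_2$ for a smooth $\Gamma$-invariant map $c\colon N_1\to B$ to a Grassmannian. By thickening and doubling, we may replace $B$ by an ordinary closed spin manifold.

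By the theorem of Hopkins and Hovey \cite{HH}, every class in $KO_k(B)$ is represented by a closed spin manifold over $B$ of dimension congruent to $k$ modulo $8$. So $[B,E_2]=f_*[B']$ for some $f\colon B'\to B$. Equivalently, $f_!(1)=[E_2]$.

By Sard's theorem we can make $f$ transverse to $c$ and to the restrictions of $c$ to all fixed sets. Then $N_2=N_1\times_BB'$ is good. Gysin maps commute with transverse pull-back, so $[N_2]=[N_1,E_1]$. Thus $\mathcal G=KO^\Gamma_n(\EG)$.

\smallskip\noindent\emph{Step 4: removing the singular set.}
Write $x=[N]$ with $N$ good, of dimension $n+8k$. Take tubular neighbourhoods of the non-free orbit type strata, in order of decreasing isotropy. Then take handle decompositions of the quotients of the truncated strata. This builds a neighbourhood $W'$ of the singular set from finitely many handles
\[
\Gamma\times_H\bigl(D^i\times D(V)\bigr),\qquad\text{attached along }\Gamma\times_H\bigl(S^{i-1}\times D(V)\bigr).
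\]
Here $H$ is finite and acts trivially on $D^i$. The representation $V$ contains the normal space of a stratum, so $\dim V\ge3$.

By the surgery theorem \cite{GL,Ga}, a psc metric with product collar extends over a handle with $\dim V\ge3$, again with product collar. The construction is equivariant; compare \cite{BB,Han}. Indeed, it uses only normal exponential maps, radial functions, linear interpolation of metrics and rotationally symmetric caps, and all of these commute with $H$.

So $W'$ has a psc metric with product collar. Let $g$ be its boundary metric and let $W$ be the closure of $N\setminus W'$. The action on $W$ is free. Theorem~\ref{thm:aps}(2) and (3) give $\Indt(W,g)=[N]=x$. \qed

\subsection{Proof of Theorem~\ref{thm:stretch}}\label{sec:stretch}

We may assume that $M/\Gamma$ is connected. Let $n=\dim M$. For a compact set $K$ put $\mult(K)=\sup\Sigma1_K$. Put
\[
v(s)=\int_0^sb(y-1)\,dy .
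\]
This function is convex and satisfies $s-2\le v(s)\le(s-1)_+$.

The deformation is built in stages, each of unit length in time. One stage is the following proposition, proved in \S\ref{sec:flow}. The term $v$ in it rewards a decrease of $|\nabla f|$. The term $U$ keeps $f$ close to a reference function $f_*$.

\begin{proposition}\label{prop:stage}
Let $j\ge0$ and $\alpha>0$, and let $q$ be smooth and invariant. Let $0\le f_*\le\bar f$ be functions in $C_c^\infty(M)$ with
\[
\supp f_*\subset K,\qquad|\nabla f_*|_{g_*}\le\tfrac12,\qquad|\nabla\bar f|_{g_*}\le\tfrac18e^{-j-1}.
\]
Let $U_t\colon\R\to[0,\infty)$, $t\in[j,j+1]$, be a smooth family of convex functions which vanish on $[-1,1]$ and satisfy
\begin{equation}\label{eq:U}
\partial_tU_t\le0,\qquad\partial_tU_t+\frac2{\alpha e^j}\,U_t''\le\frac\alpha{\mult(K)} .
\end{equation}
Denote by $\Lambda_t(g,f)$ the lowest eigenvalue on $M/\Gamma$ of
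\[
L_g-q-\Sigma\bigl(\alpha\,v(e^t|\nabla f|_g)+U_t(f-f_*)\bigr).
\]
Let $g^0\ge g_*/2$, let $f^0$ be smooth with $0\le f^0\le\bar f$, and let $\varepsilon>0$. Then there are a continuous path of metrics $g_t\ge(1-\varepsilon)g^0$ starting at $g^0$, and smooth functions $0\le f_t\le\bar f$, such that
\[
\Lambda_t(g_t,f_t)\ge\Lambda_j(g^0,f^0)-(n+1)\alpha(t-j)-\varepsilon\qquad(j\le t\le j+1).
\]
If $(g^0,f^0,q)$ depends continuously on a parameter, so do the path $g_t$ and the function $f_{j+1}$.
\end{proposition}

We now prove Theorem~\ref{thm:stretch}. At the cost of $\eta/4$ we may assume that $q$ is smooth. Put $\alpha_j=\alpha_0e^{-j/2}$, where $(n+2)\sum_j\alpha_j\le\eta/4$. Choose $0<\varepsilon_j\le\alpha_j$ with $\prod_j(1-\varepsilon_j)\ge1/2$.

Let $K_0$ be a compact set meeting every orbit. For $R\ge1$ let $K$ be its closed $4R$-neighbourhood with respect to $g_*$. Choose a smooth function $f_*\ge0$ supported in $K$, with $f_*=R$ on $K_0$ and $|\nabla f_*|_{g_*}\le1/2$. By volume comparison,
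\[
m:=\mult(K)\le e^{C_0R},
\]
with $C_0$ independent of $R$. This is all that we need to know about the group.

Let $\Upsilon$ be the solution of $\Upsilon''=b\cdot(\Upsilon+1)$ which vanishes on $(-\infty,0]$. It is convex, and $\Upsilon(y)+1\ge\cosh(y-1)$ for $y\ge1$. In stage $j$ we use $\alpha=\alpha_j$ and
\[
U_t(y)=\frac{\alpha_j}{Rm}\,e^{-R(t-j)}\,\Upsilon\bigl(p_j(|y|-\sigma_j)\bigr),\qquad p_j^2=\tfrac12R\alpha_je^j,
\]
where $\sigma_j\ge1$ is still to be chosen. These functions satisfy \eqref{eq:U}. There is a constant $C_1$, depending only on $C_0$, such that
\begin{equation}\label{eq:Ularge}
U_t(y)\ge\alpha_je^{j+1}\qquad\text{for }|y|\ge\sigma_j+\theta_j,\quad\text{where }\theta_j=C_1(R+j)/p_j .
\end{equation}
Put $\sigma_0=1$ and $\sigma_{j+1}=\sigma_j+2\theta_j$. Since $p_j=\sqrt{R\alpha_0/2}\;e^{j/4}$, we have $\sum_j\theta_j=O(\sqrt{R/\alpha_0})$. Fix $R$ so large that $\sigma_j\le R/4$ for all $j$. This determines $K$ in terms of $g_*$ and $\eta$.

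Choose compactly supported functions $f_*\le\bar f_0\le\bar f_1\le\cdots$ with $|\nabla\bar f_j|_{g_*}\le e^{-j-1}/8$. Choose odd smooth functions $\Theta_j$ such that $0\le\Theta_j'\le1$, $|\Theta_j|\le\sigma_{j+1}$, and $\Theta_j(y)=y$ for $|y|\le\sigma_j+\theta_j$.

Start with $(g,f_*)$. Since $|\nabla f_*|_g\le1$, we have $\Lambda_0(g,f_*)\ge0$. In stage $j$, apply Proposition~\ref{prop:stage} with $\bar f_j$ and $\varepsilon_j$, and truncate the result:
\[
f_t^\sharp=f_*+\Theta_j(f_t-f_*).
\]
This function lies between $f_t$ and $f_*$, and its gradient is a convex combination of theirs. So $|\nabla f_t^\sharp|\le\max(|\nabla f_t|,1)$. Where $|f_t-f_*|\le\sigma_j+\theta_j$ the gradient is unchanged. By \eqref{eq:Ularge},
\[
\alpha_jv(e^t|\nabla f_t^\sharp|)\le\alpha_jv(e^t|\nabla f_t|)+U_t(f_t-f_*).
\]
Start the next stage with $(g_{j+1},f^\sharp_{j+1})$. The new function $U$ vanishes on $f^\sharp_{j+1}-f_*$, and $\alpha_{j+1}\le\alpha_j$. So the eigenvalue does not drop between stages. We obtain a path $g_t\ge g/2$, $t\ge0$, with
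\begin{equation}\label{eq:result}
L_{g_t}\ge q-\eta/2+\Sigma\,\alpha_jv(e^t|\nabla f^\sharp_t|),\qquad|f_t^\sharp-f_*|\le R/4\qquad(j\le t\le j+1).
\end{equation}

The function $w^0=b(2f_t^\sharp/R-1/2)$ is supported in $K$ and equals $1$ on $K_0$. So $w=w^0/\Sigma w^0$ defines a map $F$ carried by $K$, and
\[
|dF|\le2\,\Sigma|\nabla w^0|\le C_2\,\Sigma(1_K|\nabla f_t^\sharp|),\qquad C_2=4\sup b' .
\]
Let $t$ be so large that $2\alpha_jm\le\eta/4$. Then \eqref{eq:result} and $v(s)\ge s-2$ give
\[
L_{g_t}\ge q-\tfrac34\eta+C_2^{-1}\alpha_0e^{t/2}\,|dF|.
\]
With $\eta$ in place of $\frac34\eta$, the same $F$ works for nearby values of $t$ and of the parameter. The inequality is preserved under convex combinations of maps. So a partition of unity in $t$ and the parameter makes $F$ depend continuously on both. Reparametrizing $t$ finishes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:stage}}\label{sec:flow}

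Choose $\chi\in C_c^\infty(M)$ with $0\le\chi\le1$ and $\chi=1$ near $\supp\bar f$. Put $m'=\mult(\supp\chi)$. Cut $[j,j+1]$ into equal intervals of length at most $c(n)/m'$, where $c(n)$ is determined in Step 1. Their number does not depend on the metric. Since $\varepsilon$ is arbitrary, it suffices to treat one such interval $[t_0,t_1]$, with initial data $\bar g\ge g_*/3$ and $0\le f^0\le\bar f$.

All metrics below will be at least $g_*/4$. Hence $|\nabla f_*|\le1$ and $e^t|\nabla\bar f|\le1/4$.

\smallskip\noindent\emph{The equations.}
Given $(g,f,t)$, put $s=e^t|\nabla f|$ and $\sn=\nabla f/|\nabla f|$. Define
\begin{gather*}
\sX=\frac2{\alpha e^t}\,b(2s-1)\,\sn,\qquad\sY=\alpha e^tv'(s)\,\sn,\\
h=\Sigma(\chi\,\sX\otimes\sY)=2\,\Sigma\bigl(\chi\,v'(s)\,\sn\otimes\sn\bigr),\qquad
\cW=q+\Sigma\bigl(\chi\cdot(\alpha v(s)+U_t(f-f_*))\bigr).
\end{gather*}
We regard $h$ as a bilinear form by means of $g$. Each of $\sX$ and $\sY$ is obtained by applying to $\nabla f$ the gradient of a smooth, radial, convex function. Both vanish where $s\le1/2$. Moreover
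\begin{equation}\label{eq:hbound}
0\le h\le2m'g,
\end{equation}
whatever the size of $\nabla f$.

Let $e^{-\phi/2}$ be the positive ground state of $L_g-\cW$ on $M/\Gamma$. Normalize it so that $d\omega=e^{-\phi}d\mathrm{vol}_g$ has mass $1$ on $M/\Gamma$. Put $\Div_\phi\sX=\Div\sX-\sX\phi$ and $\Ric_\phi=\Ric+\nabla^2\phi$.

We use three small constants $\nu,\varrho,\delta>0$, chosen in this order. Square brackets $[\,\cdot\,]$ denote the value at the latest time in $t_0+\delta\mathbb N_0$. Let $A^k_{ab}$ be the difference of the Christoffel symbols of $g$ and $\bar g$, and put
\[
\sZ^k=\nu g^{ab}A^k_{ab},\qquad\Box=\partial_t-\nu g^{ab}\bar\nabla_a\bar\nabla_b .
\]
On functions, $\Box=\partial_t-\nu\Delta_g-\sZ$. We solve
\begin{align}
\partial_tg&=-2\nu\Ric_g+\Lie_{\sZ}g+[h],\label{eq:gflow}\\
\Box f&=\Div\sX-\sX[\phi]-\sqrt\nu\,b(f/\varrho).\label{eq:fflow}
\end{align}
The stretching comes from $\partial_tg=h$ and $\partial_tf=\Div_\phi\sX$. The remaining terms regularize the system and confine $f$.

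On each interval of length $\delta$, \eqref{eq:gflow} is the Ricci--DeTurck system with a given smooth invariant forcing term. Then \eqref{eq:fflow} is a scalar uniformly parabolic equation on a manifold of bounded geometry. We solve it among functions with bounded derivatives. Both problems have unique short-time solutions which depend continuously on the data. Steps 1--3 show that the solutions exist up to $t_1$.

In Steps 1 and 2, constants $C$ may depend on $\nu$ but not on $\varrho$ or $\delta$. Constants implicit in $O(\cdot)$ depend on none of the three.

\smallskip\noindent\emph{Step 1: the metric.}
For every function $\psi$, Bochner's formula and \eqref{eq:gflow} give
\begin{equation}\label{eq:bochner}
\Box|\nabla\psi|^2=-2\nu|\nabla^2\psi|^2-[h](\nabla\psi,\nabla\psi)+2\langle\nabla\psi,\nabla\Box\psi\rangle .
\end{equation}
Put $k=g^{-1}-\bar g^{-1}$. Apply \eqref{eq:bochner} to time-independent functions whose $\bar g$-Hessian vanishes at a given point. As long as $|k|\le1/2$, we obtain
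\begin{equation}\label{eq:k}
\Box k^{ij}=-2\nu g^{ac}g^{bd}A^i_{ab}A^j_{cd}-[h]^{ij}+O(\nu),\qquad|A|\le C(n)|\bar\nabla k| .
\end{equation}
The first two terms on the right are non-positive. The maximum principle gives $g\ge(1-O(\nu))\bar g$.

For small $\nu$, \eqref{eq:hbound} and \eqref{eq:k} also give
\[
\Box|k|^2\le-\nu\bigl(1-C(n)|k|\bigr)|\bar\nabla k|^2+C(n)m'|k| .
\]
Hence $|k|\le C(n)m'(t-t_0)\le C(n)c(n)$, provided that $c(n)$ is small.

Let $p=n+3$ and take norms over space and time. The $L^p$-estimate for the heat operator \cite[Ch.~IV]{LSU} reads
\[
\|\partial_tk\|_p+\nu\|\bar\nabla^2k\|_p\le C(n)\|(\partial_t-\nu\bar\Delta)k\|_p+C\|k\|_p .
\]
The leading constant depends only on $n$, as one sees by freezing coefficients on small balls. By \eqref{eq:k},
\[
|(\partial_t-\nu\bar\Delta)k|\le C(n)\nu\bigl(|k||\bar\nabla^2k|+|\bar\nabla k|^2\bigr)+C .
\]
Also $\|\bar\nabla k\|_{2p}^2\le C(n)\|k\|_\infty\|\bar\nabla^2k\|_p$, by \cite[\S12]{Ham}. For $c(n)$ small the nonlinear terms are absorbed. So $k$ is bounded in $W^{2,1}_p$. Therefore $g$ is bounded in $C^{1,\beta}$ for some $\beta>0$, uniformly in time.

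\smallskip\noindent\emph{Step 2: the function.}
The field $\sX$ vanishes for the function $\bar f+\varrho$, and $\Box\bar f=O(\nu)$. So for small $\nu$ this function is a supersolution of \eqref{eq:fflow}. Since $0$ is a solution,
\begin{equation}\label{eq:confine}
0\le f\le\bar f+\varrho .
\end{equation}

Let $G=1+\sup|\nabla f|$, taken over any compact time interval of existence starting at $t_0$. By Step 1, $\scal_g$ is locally the sum of a bounded function and the divergence of a vector field bounded in $C^\beta$. The potential $\cW$ and the lowest eigenvalue are bounded by $CG$. Apply the Harnack inequality and the $C^{1,\beta}$-estimate \cite[Theorems 8.20 and 8.32]{GT} to the ground state, on balls of radius comparable to $G^{-1/2}$. This gives $|\nabla\phi|\le CG^{1/2}$.

In local coordinates, \eqref{eq:fflow} has the form $\partial_tf=\partial_i\bigl(a^i(x,t,\nabla f)\bigr)+a^0$. The matrix $\partial a^i/\partial f_l$ is bounded and at least $\nu g^{il}$, and $|a^0|+|\partial_xa^i|\le CG$. So each partial derivative of $f$ solves a linear uniformly parabolic equation in divergence form, with data bounded by $CG$.

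After decreasing $\beta$, the De Giorgi--Nash--Moser estimate \cite[Ch.~III, \S10]{LSU} gives $\|f\|_{C^{1,\beta}}\le CG$. Interpolation with \eqref{eq:confine} gives $G\le CG^{1/(1+\beta)}$. Hence $\|f\|_{C^{1,\beta}}\le C$.

Outside $\supp\bar f$ we have $0\le f\le\varrho$. Interpolating again, we find for small $\varrho$ that $s<1/2$ and $|f-f_*|\le1$ on $\supp(1-\chi)$. Thus $\sX$, $\sY$, $v(s)$ and $U_t(f-f_*)$ are supported where $\chi=1$. From now on we can omit $\chi$.

\smallskip\noindent\emph{Step 3: higher derivatives.}
Fix $\varrho$. Suppose that $g$ and $f$ are bounded in $C^{l,\beta}$, with $l\ge1$, uniformly in time and in $\delta$. Then $h$ and $\cW$ are bounded in $C^{l-1,\beta}$. By elliptic regularity, $\phi$ is bounded in $C^{l,\beta}$.

So in the non-divergence form of \eqref{eq:gflow} and \eqref{eq:fflow}, the coefficients and right-hand sides are bounded in $C^{l-1,\beta}$. The spatial Schauder estimates require no regularity in time \cite{Br}. They bound $g$ and $f$ in $C^{l+1,\beta}$.

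By induction, all spatial derivatives are bounded independently of $\delta$. The equations then bound their first time derivatives. So the solution exists on $[t_0,t_1]$. Moreover $h-[h]$ and $\phi-[\phi]$ tend to $0$ in $C^2$, uniformly in time, as $\delta\to0$. In Step 4 we omit the brackets, which causes an error $o(1)$ as $\delta\to0$.

\smallskip\noindent\emph{Step 4: the eigenvalue.}
Let $\Lambda(t)=\Lambda_t(g,f)$. For any variation of $(g,\cW)$, Perelman's formula \cite[\S1]{Pe} gives
\[
\dot\Lambda=-\int_{M/\Gamma}\bigl(\langle\Ric_\phi,\dot g\rangle+\dot\cW\bigr)\,d\omega .
\]
This vanishes for variations by diffeomorphisms. Write \eqref{eq:gflow} as $\dot g=-2\nu\Ric_\phi+\Lie_{\sZ+\nu\nabla\phi}g+h$, and use $\int\langle\nabla\phi,\nabla\cW\rangle\,d\omega=\int\Delta\cW\,d\omega$. We get
\begin{equation}\label{eq:lambdadot}
\dot\Lambda=\int_{M/\Gamma}\bigl(2\nu|\Ric_\phi|^2-\Box\cW\bigr)\,d\omega-\int_M\Ric_\phi(\sX,\sY)\,d\omega .
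\end{equation}

We estimate the three parts of $\Box\cW$. First, $\Box q=O(\nu)$.

Second, convexity of $U$ and \eqref{eq:fflow} give
\[
\Box\bigl(U_t(f-f_*)\bigr)\le\partial_tU+U'\Div_\phi\sX+O(\sqrt\nu)\,1_{\supp\chi}.
\]
Integrate by parts and use $\langle\sX,\nabla f\rangle\ge0$. This gives
\begin{equation}\label{eq:Uterm}
\int_M\Box\bigl(U_t(f-f_*)\bigr)d\omega\le\int_M\bigl(\partial_tU+|\sX||\nabla f_*|U''\bigr)d\omega+O(\sqrt\nu)\le\alpha+O(\sqrt\nu).
\end{equation}
The last step uses \eqref{eq:U}, $|\sX|\le2/(\alpha e^j)$, $|\nabla f_*|\le1_K$ and $\omega(K)\le\mult(K)$.

Third, \eqref{eq:bochner}, Kato's inequality and the convexity of $v$ give
\begin{equation}\label{eq:vterm}
\Box\bigl(\alpha v(s)\bigr)\le\alpha\,sv'(s)\bigl(1-\tfrac12h(\sn,\sn)\bigr)+\sY(\Div_\phi\sX).
\end{equation}
The last term of \eqref{eq:fflow} has been discarded here, because $\sY(b(f/\varrho))\ge0$.

The final term of \eqref{eq:vterm} combines with the Ricci term in \eqref{eq:lambdadot}. Indeed,
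\[
\Div_\phi(\nabla_\sY\sX)=\sY(\Div_\phi\sX)+\Ric_\phi(\sX,\sY)+\tr(\nabla\sX\circ\nabla\sY).
\]
Let $H=\nabla^2f$. Then $\nabla\sX=B_1H$ and $\nabla\sY=B_2H$, where $B_1$ and $B_2$ are Hessians of convex functions. So the trace equals $|B_1^{1/2}HB_2^{1/2}|^2\ge0$, and
\begin{equation}\label{eq:ricterm}
\int_M\bigl(\sY(\Div_\phi\sX)+\Ric_\phi(\sX,\sY)\bigr)\,d\omega\le0 .
\end{equation}

It remains to sum the first term of \eqref{eq:vterm} over $\Gamma$. At a given point let $s_\gamma$ and $\sn_\gamma$ be the translates of $s$ and $\sn$. Put $y_\gamma=v'(s_\gamma)\in[0,1]$ and $y=\sum_\gamma y_\gamma$. Then $y_\gamma=0$ if $s_\gamma\le1$, and $y_\gamma=1$ if $s_\gamma\ge2$. The matrix $\sum_\gamma y_\gamma\sn_\gamma\otimes\sn_\gamma$ has trace $y$, so its squared norm is at least $y^2/n$. Therefore
\begin{align*}
\sum_{\gamma,\gamma'}s_\gamma y_\gamma y_{\gamma'}\langle\sn_\gamma,\sn_{\gamma'}\rangle^2&\ge\frac{y^2}n+\sum_\gamma(s_\gamma-1)y_\gamma^2\ge\frac{y^2}n+\sum_\gamma(s_\gamma-2)_+,\\
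\sum_\gamma s_\gamma y_\gamma&\le2y+\sum_\gamma(s_\gamma-2)_+ .
\end{align*}
Subtracting, we obtain
\begin{equation}\label{eq:dimension}
\Sigma\Bigl(sv'(s)\bigl(1-\tfrac12h(\sn,\sn)\bigr)\Bigr)\le2y-\frac{y^2}n\le n .
\end{equation}
This bound is independent of the number of translates which meet at the point. Combining \eqref{eq:lambdadot}--\eqref{eq:dimension} gives
\[
\dot\Lambda\ge-(n+1)\alpha-O(\sqrt\nu)-o(1).
\]

\smallskip\noindent\emph{Conclusion.}
Let $g_t$ be the solution of \eqref{eq:gflow} and put $f_t=\varrho\,v(f/\varrho)$. By \eqref{eq:confine} we have $0\le f_t\le\bar f$. Also $|\nabla f_t|\le|\nabla f|$ and $|f_t-f|\le2\varrho$. So replacing $f$ by $f_t$ lowers the eigenvalue by at most $O(\varrho)$. Choosing $\nu$, then $\varrho$, then $\delta$ small enough proves the required inequalities.

Each smallness condition is locally uniform in the parameter and in the constants chosen before it. So $\nu$, $\varrho$ and $\delta$ can be taken to be continuous positive functions of the parameter. The solutions then depend continuously on it. This proves Proposition~\ref{prop:stage}, and completes the proof of Theorem~\ref{thm:stretch}. \qed

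\section{Mapping the positive scalar curvature sequence to $K$-homology}\label{sec:mapping}

\begin{proof}[Proof of Theorem~\ref{thm:mapping}]
The numbers (1)--(5) refer to Theorem~\ref{thm:aps}.

Suppose that $(W,g)$ is zero in $R^\spin_{n+1}(X)$. Then $W\cup W'$ bounds for some psc manifold $W'$, and (2) and (3) give $\Indt(W,g)=0$. If $(M,g)$ bounds a psc manifold over $\tilde X$, then (3) and (5) give $\rhot(g)=0$. Both classes are additive, so they define homomorphisms on Stolz' groups.

The left square commutes by (2), applied to a closed $W$ and $W'=\emptyset$. The middle square is (5). The right square follows from (4) and \eqref{eq:top-to-ana}, because $\rho(g)$ lifts the Dirac class. By (1) and (4), composition with \eqref{eq:top-to-ana} gives the maps $\Ind$ and $\rho$.

Now let $X=B\Gamma$, with $\Gamma$ finitely presented. The last assertion holds for $\beta$ by \cite{HH}, and for $\Indt$ by Theorem~\ref{thm:realization}. By a theorem of Stolz \cite{St}, proved in detail in \cite[Appendix D]{MWXYZ}, the kernel of $KO_n(B\Gamma)\to KO^\Gamma_n(\EG)$ lies in the subgroup generated by Dirac classes of psc manifolds. So every element of $KO^\Gamma_{n+1}(\EG,E\Gamma)$ is a sum of classes $\rhot$ and an element $j(x)$. By Theorem~\ref{thm:realization} and (5), $j(x)$ is a class $\rhot$ as well.
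\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsionfree}]
It remains to treat the eta invariants. Since $\EG\simeq E\Gamma$, Theorem~\ref{thm:aps} shows that the Dirac class of $M/\Gamma$ vanishes in $KO_n(B\Gamma)$.

Rationally, the kernel of $\beta\colon\Omega^\spin_n(B\Gamma)\to KO_n(B\Gamma)$ is spanned by products $P\times N$. Here $P$ maps trivially to $B\Gamma$, has dimension divisible by $4$, and satisfies $\hat A(P)=0$. After passing to a multiple, we may take $P$ to be psc \cite{GL}. So there is a spin bordism $W$ over $B\Gamma$ from $k$ copies of $M/\Gamma$, for some $k>0$, to a union of such products with psc product metrics. The eta invariants of these products vanish, because each contains the factor $\hat A(P)$.

By the APS theorem, $k(\eta_\pi-\eta_{\pi'})$ is, up to a factor $\pm2$, the difference of the indices of $W$ twisted by $\pi$ and by $\pi'$. This difference is determined by the index of $W$ in $KO_{n+1}(C^*_{\max}\Gamma)$. By Theorem~\ref{thm:aps}(1), that index comes from $KO_{n+1}(B\Gamma)$. On such classes the two twisted indices agree, by the Atiyah--Singer theorem. Hence $\eta_\pi=\eta_{\pi'}$.

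For $\eta_{(2)}-\eta$ the argument is the same, using the $L^2$-index theorems of Atiyah and of Ramachandran \cite{Ra}.
\end{proof}

\end{document}
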